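\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\mf}[1]{{\mathfrak #1}}
\newcommand{\mb}[1]{{\mathbf #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}

\begin{document}

\title{Superdiffusivity of two dimensional Newtonian fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider hard disks, or particles with a smooth non-negative finite
range potential, which move in the plane according to Newton's
equations, in equilibrium at a fixed small activity. No noise acts on
the particles. One of them carries a passive tag, which hops to nearby
particles at an arbitrarily small rate. We prove that the shear
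viscosity of the fluid and the diffusion coefficient of the tag cannot
both be finite. Either the viscosity at wave number $p$ is at least
$c(\log |p|^{-1})^{1/2}$ along a sequence $p\to0$, or the diffusion
coefficient at time $t$ is at least $(\log t)^{1/2-o(1)}$. The exponent
$1/2$ is the one predicted by Wainwright, Alder and Gass.
\end{abstract}

\subjclass[2020]{primary 82C70; secondary 82C05, 60K37}

\keywords{Hard disks, long time tails, viscosity, superdiffusivity}

\maketitle

\section{Introduction}

Hydrodynamics assigns to a fluid a viscosity, which damps shear waves,
and a diffusion coefficient, which spreads a dye. Alder and Wainwright
\cite{AW} discovered in simulations of hard disks that velocity
correlations decay like $1/t$, too slowly for the Green-Kubo integrals
to converge. Their explanation amounts to an argument by
contradiction. If the viscosity is finite, thermal vortices of size
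$\ell$ live for a time $\ell^2$. In the plane, each dyadic scale then
adds the same amount to the diffusion coefficient, which is therefore
infinite. A self-consistent version of the argument \cite{WAG} and the
renormalization group \cite{FNS} both predict that the two coefficients
grow like $(\log t)^{1/2}$.

The rigorous results concern stochastic models. Landim, Ram\'{\i}rez
and Yau \cite{LRY} obtained a $\log\log t$ lower bound, in the sense of
Laplace transforms, for the viscosity of a stochastic lattice gas. For
the asymmetric exclusion process the exponent is $2/3$ \cite{Y}, and
sharp asymptotics are now known for this process \cite{M} and for the
stochastic Burgers equation \cite{CMT}. For a Brownian particle in the
curl of the Gaussian free field, the $\log\log t$ bound of \cite{TV}
was improved to the $(\log t)^{1/2}$ law in \cite{CHT, CMOW, ABK}.
Gaussian Markov flows were treated in \cite{FW}. All these proofs use
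either a dissipative term in the generator of the fluid or a complete
description of the law of the flow.

Neither is available for Newton's equations. For one dimensional
Hamiltonian systems, Prosen \cite{P} and Doyon \cite{D} derived lower
bounds on transport coefficients from products of conserved
quantities. In two dimensions a single scale gives only a bounded
contribution, and one has to show that the contributions of different
scales add up. To our knowledge, no logarithmic divergence has been
established for a deterministic planar fluid.

In this paper we turn the argument of Alder and Wainwright into a
theorem for the infinite hard disk gas at a fixed activity. The dye is
a tag which rides on a particle and is handed to nearby particles at an
arbitrarily small rate, with no effect on their motion. Tags are also
passed on at random in the lattice gas simulations of \cite{HF}.
Theorem~\ref{main} states that either the viscosity reaches the
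predicted order, or the diffusion coefficient of the tag is at least
$(\log t)^{1/2-o(1)}$. No ergodic or mixing property in time is
assumed. The theorem does not say which alternative occurs; both are
expected to. It concerns the viscosity at small non-zero wave numbers,
and it does not cover a tag which never hops.

The proof constructs a test flux, in the spirit of the variational
principles of Fannjiang and Papanicolaou \cite{FP}. The flux is built
one block of scales at a time. This idea, and the recursion which
yields the exponent $1/2$, come from the work of Chatzigeorgiou, Morfe,
Otto and Wang \cite{CMOW} on a static Gaussian flow. In their setting
different scales are independent. In ours the joint law of the flow at
different times is unknown, and the test flux concentrates on rare
events, on which shear waves might decay unusually fast. We exclude
this by a weighted Littlewood-Paley inequality and a polynomial bound
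on the propagation of information. Sound waves are removed by
integration by parts in time.

\section{The model}
\label{model}

Particles of unit mass have positions $x_i(t)\in\bb R^2$ and velocities
$v_i(t)$. They are either hard disks of diameter $\sigma$ with elastic
collisions, or they obey
$$
\dot x_i=v_i\;,\qquad \dot v_i=-\sum_{j\neq i}\nabla V(x_i-x_j)\;,
$$
where $V\ge0$ is smooth, radial and vanishes for $|x|\ge\sigma$.

\subsection{The invariant state}
Fix a temperature and an activity $z>0$ with
$$
z\,\pi\sigma^2\;<\;1/e\;.
$$
Let $P$ be the Gibbs measure, with Maxwellian velocities; it is unique
in this range \cite{R}. The dynamics exists $P$-almost surely,
preserves $P$ and commutes with translations \cite{A, MPP}. We choose
units in which the density and the temperature equal one. Thus, given
the positions, the velocities are independent standard Gaussian
vectors. Denote by $E$ the expectation, by $\|\cdot\|_q$ the norm of
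$L^q(P)$ and by $\mc B_r$ the disk of radius $r$ centered at the
origin. The only further properties of the fluid that we use are the
following ones.

\begin{lemma}
\label{gibbs}
{\rm (a)} For $q\ge2$ and $f\in L^1\cap L^\infty(\bb R^2)$, with
$[f]=\|f\|_{L^2}+\|f\|_{L^\infty}$,
$$
\Big\|\sum_i f(x_i)v_i\Big\|_q\le Cq\,[f]\;,\qquad
\Big\|\sum_i f(x_i)-\int f\Big\|_q\le C_q\,[f]\;.
$$

{\rm (b)} The probability that $\mc B_r$ is empty is at most
$Ce^{-cr^2}$.

{\rm (c)} Let $r\ge1$ and consider two disks of radius $r$. If their
centers are at distance at least $4r$, two functions of the
configurations in these disks, bounded by one, have covariance at most
$C/r$ in absolute value. If the centers are at distance at least
$4r^4$, the same holds for functions of the motion in the disks during
the time interval $[-r,r]$.
\end{lemma}

\begin{proof}
(a) The potential is non-negative, so the $m$-point correlation
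function is at most $z^m$. Hence
$E\exp\sum h(x_i)\le\exp\{z\int(e^h-1)\}$ for $h\ge0$, which gives
$\|\sum f(x_i)^2\|_{q}\le Cq[f]^2$. The first bound follows by
conditioning on the positions. In our range of activities, the
truncated $m$-point correlation functions are absolutely integrable in
$m-1$ of their variables \cite[Section 4.4]{R}. By H\"older's
inequality, the $m$-th cumulant of $\sum f(x_i)$ is then bounded by
$C_m\int|f|^m\le C_m[f]^m$ for $m\ge2$. This gives the second bound.

(b) Given the configuration outside $\mc B_r$, the probability is the
inverse of a partition function. For large $r$ the disk contains $cr^2$
unit squares at distance more than $\sigma$ from each other and from
the boundary, so the partition function is at least $(1+z)^{cr^2}$.

(c) We use strong spatial mixing \cite[Theorem 2]{MP}, which holds for
$z\pi\sigma^2<e$: changing the boundary condition outside $\mc B_{3r}$
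changes the law of the configuration in $\mc B_r$ by at most
$Cr^2e^{-cr}$ in total variation. This proves the first assertion.

For the second one we may take $r$ large. It is enough to show that,
outside an event of probability $C/r$, the motion in $\mc B_r$ during
$[0,r]$ is a fixed function of the initial configuration in
$\mc B_{r^4}$; negative times are treated in the same way. We use
Sinai's cluster argument \cite{Si}. Fix $h>0$ with
$z\pi(\sigma+2h)^2<1$ and cut $[0,r]$ into $\lceil r^2\rceil$ equal
steps. By stationarity in space and time,
$E\sum_if(x_i(s))|v_i(s')|^{11}=C\int f$ for all $s,s'$ and $f\ge0$;
see \eqref{mt} below. By the inequalities of Jensen and Markov, outside
an event of probability $Cr^{2+8-11}$, every particle travels in every
step less than $h$ plus half its distance to $\mc B_{r^4}$ at the
beginning of the step.

At the beginning of a step, join two particles if their distance is at
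most $\sigma+2h$. The probability that in some step there is a chain of
$\lceil r\rceil$ distinct particles starting in $\mc B_{r^4}$ is at
most $Cr^{10}(z\pi(\sigma+2h)^2)^{r-1}$. Outside these two events, the
clusters which meet $\mc B_{r^4/2}$ have diameter at most $Cr$ and move
as isolated finite systems during the step. For $r'\le r^4/4$, the
motion in $\mc B_{r'}$ during a step is thus determined by the
configuration in $\mc B_{r'+Cr}$ at its beginning. After
$\lceil r^2\rceil$ iterations the radius is at most $Cr^3\le r^4/4$.
\end{proof}

\subsection{The tag}
Fix arbitrary constants $\gamma,\beta>0$ and let
$$
w_{ij}(t)\;=\;\gamma\, e^{-\beta|x_i(t)-x_j(t)|}\;.
$$
Given the trajectories of the particles, the tag jumps from particle
$i$ to particle $j\neq i$ at rate $w_{ij}(t)$. Let $X_t$ be its
position and $\mb E_{s,i}$ the expectation over the jumps when it
starts on particle $i$ at time $s$. With $Q=[0,1)^2$, its diffusion
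coefficient at time $t$ is
$$
D(t)\;=\;\frac1{4t}\,E\sum_{i:\,x_i(0)\in Q}\mb E_{0,i}\,|X_t-X_0|^2\;.
$$

If $m(i,j)\ge0$ is a function of the trajectories which is unchanged
when they are all translated, invariance under $\bb Z^2$ gives the mass
transport identity
\begin{equation}
\label{mt}
E\sum_{i:\,x_i(s)\in Q}\sum_jm(i,j)\;=\;
E\sum_{j:\,x_j(s')\in Q}\sum_im(i,j)\;.
\end{equation}
Since the rates are symmetric, the rows and the columns of the minimal
transition matrix have sums at most one. By \eqref{mt}, the mean number
of jumps in a finite time is finite, so the row sums equal one. By
\eqref{mt} again, so do the column sums. The fluid seen from the tag is
therefore stationary. Writing $X_t-X_0$ as a time integral plus a
martingale, we get $D(t)\le C(1+t)$ from Lemma~\ref{gibbs}(a).

\subsection{Green-Kubo formula}
For a divergence free Schwartz vector field $f$, let
$\pi_t(f)=\sum_if(x_i(t))\cdot v_i(t)$. The field $\pi$ is stationary
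in space and time and $E\,\pi_0(f)^2=\int|f|^2$. Its spectral measure
is thus of the form $(2\pi)^{-2}dp\,S_p(d\omega)$, where the $S_p$ are
probability measures on $\bb R$, and
$$
E[\pi_t(f)\pi_0(f)]=\int|\hat f(p)|^2S(p,t)\,\frac{dp}{(2\pi)^2}\;,
\qquad S(p,t)=\int\cos(\omega t)\,S_p(d\omega)\;.
$$
The function $S$ is the transverse current correlation function. It is
defined for almost every $p$, and limits in $p$ are taken outside a
null set. The linearized Navier-Stokes equations with a finite
viscosity $\nu$ assert that
\begin{equation}
\label{ns}
\lim_{p\to0}S(p,s/|p|^2)\;=\;e^{-\nu s}\qquad\text{for all }s>0\;.
\end{equation}

Without any such assumption, let
$$
\nu(p,t)\;=\;\frac{1-S(p,t)}{|p|^2\,t}\;\cdot
$$
By conservation of momentum, $\pi_t(f)-\pi_0(f)$ is the time integral
of the microscopic stress tested against $\nabla f$. Its variance is
$2t\,(2\pi)^{-2}\int|p|^2|\hat f(p)|^2\nu(p,t)\,dp$. So $\nu(p,t)$ is
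the Green-Kubo shear viscosity, in Helfand's form \cite{H}, at wave
number $p$ and time $t$. We only need it at hydrodynamic times, and we
set, for small $p$,
$$
\nu(p)\;=\;\sup\Big\{\nu(p,t)\,:\,
\frac1{\log|p|^{-1}}\le|p|^2t\le1\Big\}\;,\qquad
\nu_*\;=\;\limsup_{p\to0}\frac{\nu(p)}{(\log|p|^{-1})^{1/2}}\;\cdot
$$
The prediction of \cite{WAG, FNS} is that $0<\nu_*<\infty$ and that
$D(t)$ is of order $(\log t)^{1/2}$.

\begin{theorem}
\label{main}
For all $\gamma,\beta>0$, either $\nu_*>0$ or
\begin{equation}
\label{half}
\liminf_{t\to\infty}\frac{\log D(t)}{\log\log t}\;\ge\;\frac12\;\cdot
\end{equation}
The bound \eqref{half} also holds if \eqref{ns} is true for some finite
$\nu$. If only $\nu_*<\infty$, there is $c>0$ such that
$D(t)\ge(\log t)^{c}$ for all large $t$.
\end{theorem}

The viscosity enters the proof through the spectral weight of shear
waves at high frequencies. For $\mu>0$ let
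$$
\mf d(\mu)\;=\;\limsup_{p\to0}\,
S_p\big\{\omega:|\omega|\ge\mu\,|p|^2(\log|p|^{-1})^{1/2}\big\}\;.
$$

\begin{proposition}
\label{prop}
For each $\delta\in(0,1)$ there is $c_\delta>0$ with the following
property. If $\theta\in(0,1/2]$ and $\mu>0$ satisfy
$\mf d(\mu)\le c_\delta$ and $\mu^2\theta\le c_\delta$, then
$D(t)\ge(\log t)^{(1-\delta)\theta-o(1)}$ as $t\to\infty$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
Since $1-y^{-1}\sin y\ge1/7$ for $|y|\ge1$,
$$
S_p\{|\omega|\ge1/T\}\;\le\;\frac7T\int_0^T\{1-S(p,t)\}\,dt\;.
$$
The choice $1/T=\mu|p|^2(\log|p|^{-1})^{1/2}$ gives
$\mf d(\mu)\le4\nu_*/\mu$, because the times excluded from the
definition of $\nu(p)$ form a vanishing fraction of $[0,T]$. Under
\eqref{ns}, the choice $T=s/|p|^2$ gives $\mf d(\mu)\le4\nu s$ for all
$s>0$. Thus $\mf d$ vanishes identically if $\nu_*=0$ or if \eqref{ns}
holds. We then take $\theta=1/2$, $\mu^2=c_\delta$ and let
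$\delta\to0$. If $\nu_*<\infty$, we take $\delta=1/2$, then $\mu$
large, then $\theta$ small.
\end{proof}

The rest of the paper proves Proposition \ref{prop}. From now on $t$ is
large and $s$ denotes the running time.

\section{Coarse graining}
\label{coarse}

We first replace the backward equation of the tag by an equation in the
continuum. Let $K(x)=c\exp\{-\beta(1+|x|^2)^{1/2}\}$, normalized so that
$\int K=1$. Each derivative of $K$ is bounded by a multiple of $K$. Set
$K_i=K(x-x_i(s))$ and
$$
\rho(x,s)=\sum_iK_i\;,\qquad u(x,s)=\sum_iv_iK_i\;,\qquad
\text{so that}\quad\partial_s\rho+\nabla\cdot u=0\;.
$$
Let $k_i=e^{-\beta|x-x_i(s)|/8}$ and
$$
W(x,s)\;=\;\exp\big\{\beta\min_i|x-x_i(s)|\big\}+\sum_i(1+|v_i|)\,k_i\;.
$$
Then $\rho^{-1}+|u|\le CW$, and $W$ has finite moments of all orders by
Lemma \ref{gibbs}.

\begin{lemma}
\label{pde}
There are random fields $\Phi$, $R$ and $\mc D\ge0$ on
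$\bb R^2\times[0,t]$, with $\Phi-x\cdot e_1$, $R$ and $\mc D$ covariant
under spatial translations, such that for almost every $s$
$$
\rho\,\partial_s\Phi+u\cdot\nabla\Phi=\nabla\cdot R\;,\qquad
E\,\nabla\Phi=e_1\;,\qquad
|\partial_s\Phi|+|\nabla\Phi|+|R|\le CW^5\sqrt{\mc D}\;.
$$
The last bound also holds for the spatial gradients of these three
fields, and
$$
\int_0^tE\,\mc D(0,s)\,ds\;\le\;C\,t\,D(t)\;.
$$
\end{lemma}

\begin{proof}
Let $\phi_i(s)=\mb E_{s,i}[X_t\cdot e_1]$ and
$\phi_{ij}=\phi_j-\phi_i$. Conditioning on the first jump shows that
$\phi_i$ is absolutely continuous and that
$\dot\phi_i=-\sum_jw_{ij}\phi_{ij}$. Evaluated at the particle which
carries the tag, $\phi$ is a martingale with final value $X_t\cdot e_1$
and jumps $\phi_{ij}$. The mean sum of its squared jumps is at most the
variance of $X_t\cdot e_1$. As the transition matrix is doubly
stochastic, \eqref{mt} gives
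$$
\int_0^tE\sum_{i:\,x_i(s)\in Q}\sum_jw_{ij}\,\phi_{ij}^2\;ds\;\le\;
4tD(t)\;.
$$
This proves the last assertion for
$\mc D=\sum_{i,j}k_iw_{ij}\phi_{ij}^2$.

Let $\Phi=\rho^{-1}\sum_iK_i\phi_i$. We have
$|\Phi-x\cdot e_1|^2\le\rho^{-1}\sum_iK_i(\phi_i-x\cdot e_1)^2$, and the
last sum has a finite mean. So $\Phi-x\cdot e_1$ is integrable, with a
mean independent of $x$. Set
$$
K_{ij}\;=\;(x_j-x_i)\int_0^1K\big(x-x_i-\lambda(x_j-x_i)\big)\,d\lambda\;,
$$
so that $K_j-K_i=-\nabla\cdot K_{ij}$. By the symmetry of the rates,
$\sum_iK_i\dot\phi_i=\frac12\sum_{i,j}w_{ij}\phi_{ij}(K_j-K_i)$.
Therefore $\partial_s(\rho\Phi)+\nabla\cdot(u\Phi)=\nabla\cdot R$ with
$$
R\;=\;\frac1\rho\sum_{i,j}v_iK_iK_j\,\phi_{ij}
-\frac12\sum_{i,j}w_{ij}K_{ij}\,\phi_{ij}\;.
$$
Together with the continuity equation this is the equation of the
lemma. Moreover,
$\nabla\Phi=-\rho^{-2}\sum_{i,j}(\nabla K_i)K_j\phi_{ij}$.

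By the triangle inequality,
$$
K_iK_j\le C\sqrt{w_{ij}}\;k_i^4k_j^4\;,\qquad
w_{ij}|K_{ij}|\le C\sqrt{w_{ij}}\;k_i^2k_j^2\;,
$$
and the same holds for the derivatives in $x$. By Schwarz inequality,
$\sum_{i,j}\sqrt{w_{ij}}\,|\phi_{ij}|k_i^2k_j^2\le W\sqrt{\mc D}$. Since
$|v_i|k_i\le W$ and the spatial derivatives of $\rho$ are bounded by
$C\rho$, the fields $\nabla\Phi$, $R$ and their spatial derivatives are
bounded by $CW^3\sqrt{\mc D}$. The equation then gives the bounds on
$\partial_s\Phi$. These estimates justify the termwise differentiation
above. They also show that $\nabla\Phi$ is integrable for almost every
$s$, so that $E\,\nabla\Phi=e_1$.
\end{proof}

\section{Separation of scales}
\label{scales}

Fix $\theta\in(0,1/2]$ and $\mu>0$ with $\mu^2\theta\le1$, and a number
$\epsilon\in(0,1)$ to be chosen in terms of $\delta$. Set
$$
n=\lfloor\tfrac12\log_2t\rfloor\;,\qquad g=\lceil(\log n)^3\rceil\;,
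\qquad n_k=\lceil g^5(1+\epsilon)^k\rceil\;,\qquad\ell_k=2^{n_k}\;.
$$
Let $N$ be the largest integer with $n_N\le n$. Then $\ell_N^2\le t$
and $N=O(\log n)$.

A \emph{stationary field} is a function $A(x,s)$ of the trajectories
which is covariant under translations of space and time. We write
$A\preceq\lambda$ if $\|A(0,0)\|_q\le\lambda\exp\{O((\log n)^2)\}$ for
each $q<\infty$. We call $A$ \emph{tame} if $A\preceq1$, and
\emph{negligible} if for each $q<\infty$ there is $c>0$ such that
$\|A(0,0)\|_q=O(e^{-cg})$. The product of a tame field and a negligible
one is negligible, and so is a sum of $O(n)$ negligible fields. The
constants in $\preceq$, $O(e^{-cg})$ and $o(1)$ may depend on all the
fixed parameters, but they are uniform in $t$ and in the indices of the
scales. The constants denoted by $C$ and $C_q$ do not depend on
$\epsilon$, $\theta$ or $\mu$ either, provided $t$ is large.

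The spatial spectrum of a field is the support of its Fourier transform
in $x$. Spectra add under multiplication, and stationary fields with
disjoint spectra are orthogonal. If the spatial spectrum of $A$ lies in
$\{|p|\le\lambda\}$, then $\|\nabla A\|_q\le C\lambda\|A\|_q$ by
Bernstein's inequality. The same statements hold in time.

\subsection{Dyadic decomposition}
Let $\chi:\bb R\to[0,1]$ be smooth, even, non-increasing on $\bb R_+$,
equal to one on $[-1,1]$ and supported in $[-2,2]$. Let
$\chi_0(p)=1-\chi(2|p|)$ and $\chi_m(p)=\chi(2^m|p|)-\chi(2^{m+1}|p|)$
for $m\ge1$. Denote by $\Pi_m$ the spatial Fourier multiplier with
symbol $\chi_m$, and by $\mc T_\Omega$ the multiplier in time with
symbol $\chi(\omega/\Omega)$. Let $J$ be the rotation by $\pi/2$ and
$\nabla^\perp=J\nabla$. Define
$$
h_m=\Pi_m\Delta^{-1}\nabla^\perp\cdot u\;,\qquad
\xi_m=-\Pi_m\Delta^{-1}\nabla\rho\;.
$$
By the continuity equation, $\Pi_m\rho=-\nabla\cdot\xi_m$ and
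$\Pi_mu=\nabla^\perp h_m+\partial_s\xi_m$. These fields are sums over
the particles with Schwartz kernels. For $m\ge1$ the kernels of $h_m$
and $\xi_m$ are of the form $K*[2^{-m}\psi(2^{-m}\cdot)]$, with $\psi$
a fixed Schwartz function of integral zero. By Lemma \ref{gibbs}(a),
\begin{equation}
\label{mom}
\|h_m\|_q\le Cq\;,\quad\|\xi_m\|_q\le C_q\;,\quad
\|\nabla h_m\|_q+\|\nabla\xi_m\|_q+\|\partial_s\xi_m\|_q\le C_q2^{-m}\;.
\end{equation}
With $H=\sum_{m<n_N}h_m$ and $\xi=\sum_{m<n_N}\xi_m$, we obtain in the
same way
\begin{equation}
\label{dec}
\rho=1-\nabla\cdot\xi+\rho_*\;,\qquad
u=\nabla^\perp H+\partial_s\xi+u_*\;,\qquad
\rho_*\,,\,u_*\preceq\ell_N^{-1}\;.
\end{equation}

\subsection{Averaging}
We call $A$ \emph{$r$-local} if $A(0,0)$ is within distance
$O(e^{-cg})$ in $L^2(P)$ either of a function of the initial
configuration in $\mc B_r$, or of a function of the motion in
$\mc B_{r^{1/4}}$ during $[-r^{1/4},r^{1/4}]$. Locality is checked by
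cutting off the tails of the kernels and applying Lemma \ref{gibbs}.
For instance, $|h_m|^q$ is $r$-local if $r\ge2^{m+g/2}$.

\begin{lemma}
\label{avg}
Let $A$ and $G$ be tame. Suppose that $A$ is $r$-local, $r\ge2^g$, and
that the spatial spectrum of $G$ lies in $\{|p|\le2^{-g/4}/r\}$. Then
$$
E[AG]\;=\;E[A]\,E[G]+O(e^{-cg})\;.
$$
\end{lemma}

\begin{proof}
Truncate the local approximation of $A$ at height $e^{c'g}$, with
$c'>0$ small. As $A$ is tame, the error in $L^2(P)$ is still
$O(e^{-cg})$. Lemma \ref{gibbs}(c) then gives
$\Cov(A(0,0),A(x,0))=O(e^{-cg})$ for $|x|\ge4r$. Let $\psi$ be the
kernel of $\chi(2^{g/4}r|p|)$. Then $\psi*G=G$, so that
$\Cov(A,G)=\Cov(\psi*A,G)$. Since $\|\psi\|_{L^1}\le C$ and
$\|\psi\|_{L^\infty}\le C2^{-g/2}r^{-2}$, the variance of $\psi*A$ is at
most $C2^{-g/2}\|A\|_2^2+O(e^{-cg})$.
\end{proof}

The next estimate allows a different time average on each scale. It
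uses no information on correlations in time.

\begin{lemma}
\label{lp}
Fix $q\ge2$ and a smooth function $\Gamma$ on $\bb R^2\setminus\{0\}$.
Let $G\ge0$ be tame, with spatial spectrum in $\{|p|\le C/\ell_k\}$,
and let $I$ be a set of positive integers $m\le\min\{n,n_k-g\}$. For
$m\in I$, let $A_m$ be obtained from $h_m$ by applying the multiplier
$\Gamma(2^mp)$ and convolving in time with a signed measure of total
variation at most $C$. Then
$$
E\Big[\,\Big|\sum_{m\in I}A_m\Big|^q\,G\Big]\;\le\;
C_q\,|I|^{q/2}\,E[G]+O(e^{-cg})\;.
$$
\end{lemma}

\begin{proof}
Before the convolution in time, $|A_m|^q$ has mean at most $C_q$ and is
$2^{-g/2}\ell_k$-local. Apply Lemma \ref{avg} to this field and to each
time translate of $G$. Jensen's inequality gives
\begin{equation}
\label{one}
E[\,|A_m|^qG]\;\le\;C_q\,E[G]+O(e^{-cg})\;.
\end{equation}

By rescaling a fixed Schwartz function, choose $\psi$ with
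$\int|\psi|^q=1$, with spectrum in $\{|p|\le2^{g/2}/\ell_k\}$ and with
$\int|x||\psi|^q\le C_q2^{-g/2}\ell_k$. Since
$\nabla G\preceq\ell_k^{-1}$, for every tame $A$ we have, at time zero,
\begin{equation}
\label{freeze}
E\Big[G(0)\int|\psi(x)|^qA(x)\,dx\Big]\;=\;E[AG]+O(e^{-cg})\;.
\end{equation}
Almost surely, $\psi A_m$ belongs to $L^q(\bb R^2)$ and has its
spectrum in $\{2^{-m-2}\le|p|\le2^{-m+2}\}$. For such functions the
Littlewood-Paley inequality \cite[Chapter IV]{St} is the first bound in
$$
\int\Big|\sum_m\psi A_m\Big|^q\le
C_q\int\Big(\sum_m|\psi A_m|^2\Big)^{q/2}\le
C_q\,|I|^{q/2-1}\sum_m\int|\psi A_m|^q\;.
$$
Multiply by $G(0)$, take expectations, use \eqref{freeze} on both sides
and conclude by \eqref{one}.
\end{proof}

\section{Dual representation}
\label{dual}

A lower bound on $D(t)$ is obtained from a density perturbation $F$
which, advected by the fluid, carries a unit mean flux up to a
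remainder $B$. The cost is the size of $\nabla F$ and of $B$. We start
from $F=0$, $B=e_1$ and lower the cost by bringing in the vortices
block by block, from the largest ones to the smallest.

\subsection{The test flux}
For $1\le k\le N$ let $I_k=\{m:n_{k-1}\le m<n_k-g\}$ and
$$
\Omega_k=2^g\ell_{k-1}^{-2}\;,\qquad\omega_m=4\mu\,4^{-m}\sqrt m\;.
$$
Define
\begin{gather*}
H_k=\sum_{n_{k-1}\le m<n_k}h_m\;,\qquad
\bar H_k=\mc T_{\Omega_k}H_k\;,\\
P_k=\sum_{m\in I_k}\mc T_{\omega_m}\Delta^{-1}h_m\;,\qquad
M_k=\nabla^2P_k\;,\qquad\tau_k=\partial_sP_k\;.
\end{gather*}
Here $M_k$ is the Hessian matrix of $P_k$. The multiplier
$(1-\chi(\omega/\Omega))/(i\omega)$ has a kernel of $L^1$ norm
$C/\Omega$. Hence $H_k-\bar H_k=\partial_sZ_k$ for a stationary field
$Z_k$, and
\begin{equation}
\label{size}
Z_k\preceq2^{-g}\ell_{k-1}^2\;,\qquad P_k\preceq4^{-g}\ell_k^2\;,
\qquad\nabla P_k\preceq2^{-g}\ell_k\;.
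\end{equation}

Let $c_0=(\log2)/4\pi$ and $r_k=c_0\theta^{-1}g^5(1+\epsilon)^{k-1}$.
Set $a_k=0$, $b_k=e_1$ for $k>N$ and, for $k=N,\dots,1$,
\begin{equation}
\label{rec}
\begin{aligned}
a_k&=a_{k+1}+r_k^{-1}M_kJb_{k+1}\;,\\
b_k&=b_{k+1}+\bar H_kJa_k-JM_ka_{k+1}-r_k^{-1}\tau_kJb_{k+1}\;.
\end{aligned}
\end{equation}
The cost at stage $k$ is
$$
\mc E_k=E[G_k]\;,\qquad G_k=r_k|a_k|^2+|b_k|^2\;.
$$

For large $t$ and all $q\ge2$, the fields $\bar H_k$, $M_k$, $\tau_k$
have $L^q$ norms at most $qn^2$. The fields $a_k$, $b_k$ are bounded by
products of $O(\log n)$ factors of this size, so they are tame by
H\"older's inequality. Adding the spectra in \eqref{rec}, we see that
$a_k$ and $b_k$ have their spectra in $\{|p|\le C/\ell_{k-1}\}$ and
$\{|\omega|\le C\Omega_k\}$. The field $a_k$ does not contain
$\bar H_k$, so its frequencies are $O(\sqrt n\,\ell_{k-1}^{-2})$.
Therefore
\begin{equation}
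\label{slow}
\nabla a_k\,,\,\nabla b_k\preceq\ell_{k-1}^{-1}\;,\qquad
\partial_sa_k\preceq\ell_{k-1}^{-2}\;,\qquad
\partial_sb_k\preceq2^g\ell_{k-1}^{-2}\;.
\end{equation}

\begin{lemma}
\label{flux}
Let $U=\nabla^\perp(H_1+\dots+H_N)$. There are a stationary vector
field $Y$ and a stationary scalar field $\Xi$ such that, with
$$
F=\nabla\cdot Y\;,\qquad B=e_1+\nabla^\perp\Xi-\partial_sY-UF\;,
$$
the fields $\nabla F-a_1$, $B-b_1$ and $\partial_sF$ are negligible.
Moreover, $F\preceq2^{-g}\ell_N$ and $Y\preceq2^{-g}\ell_N^2$.
\end{lemma}

\begin{proof}
Start from $Y_{N+1}=0$, $\Xi_{N+1}=0$ and set
\begin{gather*}
y_k=r_k^{-1}P_kJb_{k+1}+Z_kJa_k\;,\qquad Y_k=Y_{k+1}+y_k\;,\qquad
F_k=\nabla\cdot Y_k\;,\\
\Xi_k=\Xi_{k+1}+H_kF_k-\nabla P_k\cdot a_{k+1}\;.
\end{gather*}
Let $U_k=\nabla^\perp\sum_{k\le l\le N}H_l$ and
$B_k=e_1+\nabla^\perp\Xi_k-\partial_sY_k-U_kF_k$. We take $Y=Y_1$ and
$\Xi=\Xi_1$. In this proof, $\simeq$ stands for equality up to a
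negligible field.

The spatial spectrum of $y_k$ lies in $\{|p|\le C/\ell_{k-1}\}$. By
\eqref{size}, \eqref{slow} and Bernstein's inequality,
$y_k\preceq2^{-g}\ell_k^2$, $\nabla\cdot y_k\preceq2^{-g}\ell_k$ and
\begin{gather*}
\nabla(\nabla\cdot y_k)\simeq r_k^{-1}M_kJb_{k+1}\;,\qquad
\nabla^\perp(\nabla P_k\cdot a_{k+1})\simeq JM_ka_{k+1}\;,\\
\partial_sy_k\simeq r_k^{-1}\tau_kJb_{k+1}+(H_k-\bar H_k)Ja_k\;.
\end{gather*}
Indeed, each omitted term is $\preceq2^{-g}$. This gives the bounds on
$Y$ and $F$ and, by summation, $\nabla F_k\simeq a_k$. As
$\partial_sy_k$ is tame, $\partial_sF\preceq\ell_0^{-1}$. Finally,
$$
B_k-B_{k+1}=H_kJ\nabla F_k-\nabla^\perp(\nabla P_k\cdot a_{k+1})
-\partial_sy_k-U_{k+1}\,\nabla\cdot y_k\;.
$$
The last term is negligible because $U_{k+1}\preceq\ell_k^{-1}$. By
\eqref{rec}, the others add up to $b_k-b_{k+1}$ plus a negligible
field. Summing over $k$ gives $B\simeq b_1$.
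\end{proof}

\subsection{The lower bound}

\begin{lemma}
\label{thomson}
We have $D(t)^{-1}\le Cg^{14}\,\mc E_1+O(e^{-cg})$.
\end{lemma}

\begin{proof}
Choose a smooth $\zeta\ge0$ supported in $(0,t)$, with $\int\zeta=1$,
$\zeta\le C/t$ and $|\zeta'|\le C/t^2$. Let
$\langle A\rangle=\int\zeta(s)E[A(0,s)]\,ds$. For a stationary scalar
field $f$ and a stationary vector field $\mc J$, set
$$
\Lambda(f,\mc J)\;=\;\langle f\,\partial_s\Phi+\mc J\cdot\nabla\Phi\rangle\;.
$$
By Lemma \ref{pde} and Schwarz inequality,
\begin{equation}
\label{cs}
|\Lambda(f,\mc J)|+|\langle\mc J\cdot R\rangle|\;\le\;
C\,D(t)^{1/2}\,\big\|W^5(|f|+|\mc J|)\big\|_2\;.
\end{equation}
We write $\approx$ for equality up to $O(e^{-cg})D(t)^{1/2}$. Thus
negligible fields may be dropped from $\Lambda$.

All the fields that we differentiate below are smooth in $x$, and
absolutely continuous in $s$ whenever $\partial_s$ is applied. They
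have finite moments together with these derivatives. The expectation of
a spatial divergence vanishes, so Lemma \ref{pde} gives
\begin{equation}
\label{weak}
\Lambda(0,e_1)=1\;,\qquad
\Lambda(\rho f,uf)=-\langle\nabla f\cdot R\rangle\;.
\end{equation}
For stationary $Y'$ and $\Xi'$ we have
$\nabla^\perp\Xi'\cdot\nabla\Phi=\nabla^\perp\cdot(\Xi'\nabla\Phi)$ and
$$
(\nabla\cdot Y')\,\partial_s\Phi-\partial_sY'\cdot\nabla\Phi
=\nabla\cdot(Y'\partial_s\Phi)-\partial_s(Y'\cdot\nabla\Phi)\;.
$$
Hence, if $Y'/t$ is negligible,
\begin{equation}
\label{curl}
\Lambda(\nabla\cdot Y',\nabla^\perp\Xi'-\partial_sY')
\;=\;\int\zeta'(s)\,E[Y'\cdot\nabla\Phi]\,ds\;\approx\;0\;.
\end{equation}
Let $f\preceq2^{-g}\ell_N$. Insert \eqref{dec} in \eqref{weak} and use
\eqref{curl} with $Y'=-f\xi$. Since $f\rho_*$ and $fu_*$ are
negligible,
\begin{equation}
\label{key}
\Lambda\big(f+\xi\cdot\nabla f\,,\,f\nabla^\perp H-\xi\,\partial_sf\big)
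\;\approx\;-\langle\nabla f\cdot R\rangle\;.
\end{equation}

We first remove the long sound waves. Let $\xi^<=\sum_{m<g}\xi_m$ and
take $f=(\xi-\xi^<)\cdot a_1$. This field is tame, and $\nabla f$,
$\partial_sf$ are negligible by \eqref{mom} and \eqref{slow}. By
\eqref{curl} with $\Xi'=fH$,
$\Lambda(0,f\nabla^\perp H)=-\Lambda(0,H\nabla^\perp f)\approx0$. So
\eqref{key} reduces to
$$
\Lambda\big((\xi-\xi^<)\cdot a_1\,,\,0\big)\;\approx\;0\;.
$$

Next take $f=F$. Let $H^<=\sum_{m<n_0}h_m$, so that
$\nabla^\perp H=U+\nabla^\perp H^<$. By Lemma \ref{flux}, the previous
display and \eqref{curl} with $\Xi'=FH^<$, formula \eqref{key} becomes
$$
\Lambda(F,UF)\;\approx\;-\langle a_1\cdot R\rangle
+\Lambda(-\xi^<\cdot a_1\,,\,H^<Ja_1)\;.
$$
On the other hand, \eqref{curl} with $Y'=Y$, $\Xi'=\Xi$ reads
$\Lambda(F,UF+B)\approx\Lambda(0,e_1)=1$. Therefore
$$
1\;\approx\;-\langle a_1\cdot R\rangle
+\Lambda(-\xi^<\cdot a_1\,,\,b_1+H^<Ja_1)\;.
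$$
As $r_1\ge1$, \eqref{cs} yields
$$
D(t)^{-1}\;\le\;C\,E\big[W^{10}(1+|\xi^<|+|H^<|)^2\,G_1\big]+O(e^{-cg})\;.
$$
By \eqref{mom}, $\|H^<\|_q\le Cqg^5$ for all $q\ge2$, so that
$|H^<|\le g^6$ outside an event of probability $O(e^{-cg})$. The field
$W^{10}(1+|\xi^<|)^2$ is $4^g$-local and has mean at most $Cg^2$.
Lemma~\ref{avg} concludes the proof.
\end{proof}

\section{Fourier computations}
\label{fourier}

It remains to estimate $\mc E_1$. Let $\eta=\theta\epsilon$. We compare
the coefficients in \eqref{rec} with fields which depend on the
configuration at a single time,
$$
H_k^0=\sum_{m\in I_k}h_m\;,\qquad M_k^0=\nabla^2\Delta^{-1}H_k^0\;.
$$
Let also $H_k^1=\mc T_{\Omega_k}H_k^0$, $T_k=|\tau_k|/r_k$ and
$$
\Upsilon_k=\frac{|M_k-M_k^0|+|H_k^1-H_k^0|}{\sqrt{r_k}}\;,\qquad
\Psi_k=\frac{|M_k|+|M_k^0|+|H_k^1|}{\sqrt{r_k}}+T_k\;.
$$
Set $\Psi_k=0$ for $k>N$. Since $|I_k|\le C\eta\,r_k$ and
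$4^m\omega_m\le C\mu(\theta r_k)^{1/2}$ for $m\in I_k$, Lemma~\ref{lp}
gives, for $l\le k$ and $q\ge2$,
\begin{equation}
\label{weight}
\begin{aligned}
E[\Psi_l^q\,G_{k+1}]&\le C_q\,\eta^{q/2}\,\mc E_{k+1}+O(e^{-cg})\;,\\
E[T_k^2\,G_{k+1}]&\le C\mu^2\theta\,\eta\,\mc E_{k+1}+O(e^{-cg})\;.
\end{aligned}
\end{equation}
The first bound also holds for $k>N$, when $G_{k+1}=1$.

\begin{lemma}
\label{second}
The matrices $r_k^{-1}E[(M_k^0)^2]$ and
$r_k^{-1}E[H_k^0(H_k^0\,\mathrm{Id}-M_k^0)]$ are both equal to
$(\eta+o(1))\,\mathrm{Id}$. Moreover,
$E[\Upsilon_k^2]\le C\eta\,(\mf d(\mu)+o(1))$.
\end{lemma}

\begin{proof}
Let $\chi^{(k)}=\sum_{m\in I_k}\chi_m$. The spectral measure of $H_k^0$
is
$$
\chi^{(k)}(p)^2\,\frac{\hat K(p)^2}{|p|^2}\,
\frac{dp}{(2\pi)^2}\,S_p(d\omega)\;.
$$
Its mass is $2c_0|I_k|+O(1)=2(\eta+o(1))r_k$, and its marginal in $p$
is radial. The field $M_k^0$ is obtained from $H_k^0$ by the multiplier
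$p\otimes p/|p|^2$. This is a projection, with angular average
$\frac12\mathrm{Id}$. The first assertion follows.

On the support of $\chi_m$, $m\in I_k$, we have
$\mu|p|^2(\log|p|^{-1})^{1/2}\le\omega_m\le\Omega_k$. As $\chi_m\ge0$,
the fields $M_k-M_k^0$ and $H_k^1-H_k^0$ are obtained from $H_k^0$ by
multipliers which are bounded by one and vanish for
$|\omega|<\mu|p|^2(\log|p|^{-1})^{1/2}$. This proves the second
assertion.
\end{proof}

We now show that $\Upsilon_k$ remains small under the weight $G_{k+1}$.
Let $L$ be the smallest integer with $(1+\epsilon)^L\ge9$. We first
record that the field $\bar H_k-H_k^1$ contains only $g$ dyadic scales.
By \eqref{mom}, outside an event of probability $O(e^{-cg})$,
\begin{equation}
\label{top}
|\bar H_k-H_k^1|\;\le\;g^2\;=\;o(\sqrt{r_k})\qquad
\text{for all }k\le N\;.
\end{equation}
The exceptional event contributes $O(e^{-cg})$ to the expectation of
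any tame field.

\begin{lemma}
\label{tilt}
There is a constant $C_\epsilon$, independent of $\theta$ and $\mu$,
such that for $k\le N$
$$
E[\Upsilon_k\Psi_k\,G_{k+1}]\;\le\;
C_\epsilon\,\eta\,\big(\mf d(\mu)^{1/2}+o(1)\big)\,\mc E_{k+L+1}
+O(e^{-cg})\;.
$$
\end{lemma}

\begin{proof}
On the event \eqref{top}, the recursion \eqref{rec} gives
$G_l\le C(1+\Psi_l)^4G_{l+1}$. Up to $O(e^{-cg})$, the left hand side
is thus at most
\begin{equation}
\label{prod}
C^L\,E\Big[\Upsilon_k\,\Psi_k\prod_{l=k+1}^{k+L}(1+\Psi_l)^4\;
G_{k+L+1}\Big]\;.
\end{equation}
The kernels which define $\Upsilon_k$ have width $O(2^{-g}\ell_k)$ in
space and $O(4^{-g}\ell_k^2)$ in time. Up to a negligible error,
$\Upsilon_k^2$ is therefore a function of the motion in
$\mc B_{\ell_k^2}$ during $[-\ell_k^2,\ell_k^2]$; that is, it is
$\ell_k^8$-local. The spatial spectrum of $G_{k+L+1}$ lies in
$\{|p|\le C/\ell_{k+L}\}$, and $C/\ell_{k+L}\le2^{-g/4}\ell_k^{-8}$ by
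the choice of $L$. By Lemmas \ref{avg} and \ref{second},
$$
E[\Upsilon_k^2\,G_{k+L+1}]\;\le\;
C\eta\,(\mf d(\mu)+o(1))\,\mc E_{k+L+1}+O(e^{-cg})\;.
$$
Apply H\"older's inequality to \eqref{prod} for the measure
$G_{k+L+1}\,dP$, with exponent $2$ for $\Upsilon_k$, $4$ for $\Psi_k$
and $4L$ for each of the other factors. All the factors but the first
are estimated by \eqref{weight}, with $k+L$ in place of $k$.
\end{proof}

\begin{lemma}
\label{step}
For $1\le k\le N$,
\begin{align*}
\mc E_k\;\le\;&\big\{1-\eta+C\eta(\sqrt\epsilon+\mu\sqrt\theta)+o(1)\big\}
\,\mc E_{k+1}\\
&+\;C_\epsilon\,\eta\,\big(\mf d(\mu)^{1/2}+o(1)\big)\,\mc E_{k+L+1}
+O(e^{-cg})\;.
\end{align*}
\end{lemma}

\begin{proof}
We drop the index $k$ from the coefficients and identify scalars with
multiples of the identity. Let
$\mb z=(\sqrt r\,a_{k+1},b_{k+1})\in\bb R^4$, so that
$|\mb z|^2\le G_{k+1}$. A symmetric $2\times2$ matrix satisfies
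$JM=(\tr M-M)J$. Hence \eqref{rec} can be written as
$$
(\sqrt r\,a_k,b_k)\;=\;(1+\bb L+\bb Q)\,\mb z
+\big(0,(\bar H-H^1)Ja_k\big)\;,
$$
where
$$
\bb L=\frac1{\sqrt r}\begin{pmatrix}0&MJ\\(M+H^1-\tr M)J&-\tau J/\sqrt r
\end{pmatrix},\quad
\bb Q=-\frac1r\begin{pmatrix}0&0\\0&H^1(\tr M-M)\end{pmatrix}.
$$
The first component of $(1+\bb L+\bb Q)\mb z$ is $\sqrt r\,a_k$. By
\eqref{top},
$$
\mc E_k\;\le\;(1+o(1))\,E\,|(1+\bb L+\bb Q)\mb z|^2+O(e^{-cg})\;.
$$

Let $\bb L_0$, $\bb Q_0$ be the same matrices with $(M^0,H^0,0)$ in
place of $(M,H^1,\tau)$. Note that $\tr M^0=H^0$. We have
$|\bb L|+|\bb L_0|\le C\Psi$, $|\bb Q|\le C\Psi^2$,
$|\bb L-\bb L_0|\le C(\Upsilon+T)$ and
$|\bb Q-\bb Q_0|\le C\Upsilon\Psi$. Expanding the square,
\begin{align*}
|(1+\bb L+\bb Q)\mb z|^2\;\le\;&|\mb z|^2+2\,\mb z\cdot\bb L\mb z
+\mb z\cdot(\bb L_0^*\bb L_0+2\bb Q_0)\mb z\\
&+\;C\,(\Upsilon\Psi+T\Psi+\Psi^3+\Psi^4)\,G_{k+1}\;.
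\end{align*}
By Lemma \ref{tilt}, \eqref{weight} and Schwarz inequality, the
expectation of the second line is bounded by the error terms in the
statement.

The entries of $\bb L$ have their spatial spectra in
$\{|p|\ge2^g/\ell_k\}$, and those of $\mb z\otimes\mb z$ in
$\{|p|\le C/\ell_k\}$. So $E[\mb z\cdot\bb L\mb z]=0$. The matrix
$\bb L_0^*\bb L_0+2\bb Q_0$ is $2^{-g/2}\ell_k$-local, and by Lemma
\ref{second} its mean is
$(\eta+o(1))\operatorname{diag}(\mathrm{Id},-\mathrm{Id})$. By Lemma
\ref{avg}, the first three terms on the right hand side have
expectation
\begin{equation}
\label{flow}
(1+\eta+o(1))\,r_k\,E|a_{k+1}|^2+(1-\eta+o(1))\,E|b_{k+1}|^2+O(e^{-cg})\;.
\end{equation}
Since $\theta\le1/2$, we have $r_{k+1}=(1+\epsilon)r_k\ge(1+2\eta)r_k$.
As $(1+\eta)/(1+2\eta)\le1-\eta+2\eta^2$, expression \eqref{flow} is at
most $(1-\eta+2\eta^2+o(1))\,\mc E_{k+1}+O(e^{-cg})$.
\end{proof}

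\begin{proof}[Proof of Proposition \ref{prop}]
Choose $\epsilon$ so that $C\sqrt\epsilon\le\delta/8$, where $C$ is the
constant of Lemma \ref{step}. This fixes $L$ and $C_\epsilon$. If
$c_\delta\le1$ is small enough, then for large $t$ and all $k\le N$,
$$
\mc E_k\;\le\;(1-\eta+\delta\eta/2)\,\mc E_{k+1}
+2^{-L-1}\delta\eta\,\mc E_{k+L+1}+O(e^{-cg})\;.
$$
Let $\lambda=1-(1-\delta)\eta\in[1/2,1)$. For $k>N$ we have
$\mc E_k=1\le\lambda^{N+1-k}$. Since $\lambda^{-L}\le2^L$ and the two
coefficients add up to less than one, downward induction gives
$\mc E_k\le\lambda^{N+1-k}+(N+1-k)\,O(e^{-cg})$ for $k\le N$. Now
$\epsilon N\ge\log(n/g^5)-1$, so that
$$
\mc E_1\;\le\;e^{-(1-\delta)\theta\epsilon N}+O(e^{-cg})
\;\le\;n^{-(1-\delta)\theta+o(1)}\;.
$$
Recall that $g=n^{o(1)}$ and that $n$ is of order $\log t$. The
proposition follows from Lemma \ref{thomson}.
\end{proof}

\bigskip

The exponent $1/2$ can be read off from \eqref{flow}. A block of
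vortices lowers the weight of the flux by the factor $1-\eta$ and
raises the weight of the gradient by the factor $1+\eta$, with the same
$\eta$. The ratio $r_k$ of the two weights must therefore grow at least
twice as fast as the cost decays, and $r_k$ is proportional to the
number of scales.

Newton's equations were used only through stationarity, the Maxwellian
law of the velocities and Lemma \ref{gibbs}. Theorem \ref{main} thus
holds at any density, and for any stationary system of locally
Lipschitz trajectories, for which these properties are true.

We end with a heuristic remark on the role of the hopping. A bound on
$\nu(p)$ allows shear waves to oscillate at frequency $|p|^2$ instead
of decaying. A particle in such a flow could have its displacement by
each vortex undone half a period later, and the scales would not add
up. A tag which hops forgets the phase of the vortex. To treat
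$\gamma=0$ one would presumably have to exclude memory of this kind,
and we do not know how to do so for Newton's equations.

\end{document}
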